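\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newtheorem{fact}{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\gauss}[2]{\mathsf{N}(#1,#2)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\av}[1]{\langle #1\rangle}
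\newcommand{\ntr}{\overline{\operatorname{tr}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator*{\plim}{plim}

\title{TAP Equations and Marginal Stability at Every Temperature\\ for Spin Glass Dynamics with Semi-Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The physical theory of mean-field spin glasses makes two predictions about their dynamics at long times. The magnetization should solve the Thouless--Anderson--Palmer (TAP) equations, and in the glassy phase the solution reached should be marginally stable. The same is expected of the sine model of Marinari, Parisi and Ritort, which has no disorder. We prove both predictions for Langevin dynamics, at every temperature, for rotationally invariant and semi-random coupling matrices. The time-averaged configuration always solves the TAP equations. Either it is the replica symmetric solution computed by memory-free approximate message passing, or it satisfies Plefka's stability condition with equality. In particular, the dynamics of the Sherrington--Kirkpatrick model is marginal everywhere beyond the de Almeida--Thouless line, and the deterministic sine model is a marginal glass at low temperature.
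\end{abstract}

\tableofcontents

\section{Introduction}

The TAP equations \cite{TAP} are nonlinear equations that the magnetization of each state of a mean-field spin glass is expected to satisfy. They are also the fixed point equations of approximate message passing (AMP) algorithms \cite{Bol,CO}. At high temperature there is one relevant state, and AMP finds it. At low temperature there should be many, and one wants to know which of them the system reaches. For a symmetric matrix $J\in\R^{N\times N}$ and a potential $U$, the standard model for this question is the Langevin dynamics
\begin{equation}\label{eq:sde}
dx(t)=\big(Jx(t)-U'(x(t))\big)\,dt+\sqrt2\,dB(t).
\end{equation}
It is reversible for the Gibbs measure $\pi(dx)\propto\exp\big(\frac12x^{\mathsf T}Jx-\sum_iU(x_i)\big)dx$. The temperature is absorbed in $J$ and $U$.

The answer proposed in physics is that the system relaxes to a solution of the TAP equations, and that in the glassy phase this solution lies exactly on the boundary of stability \cite{SZ,CK93,CK94,Bir}. Disorder is not thought to be essential. Marinari, Parisi and Ritort \cite{MPR} argued that the Ising model coupled by the discrete sine transform is a glass of the same kind as the random orthogonal model, whose couplings have Haar eigenvectors. Parisi and Potters \cite{PP} derived TAP equations common to the two models. For special values of $N$ the sine model has crystalline ground states that the random model lacks \cite{MPR}. At low temperature the proposed equivalence therefore concerns the glassy states seen by the dynamics.

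Dudeja, Lu and Sen \cite{DLS} gave a rigorous form of this universality for AMP, for \emph{semi-random} matrices whose only randomness is a conjugation by random signs. By later work \cite{DSL,WZF}, iterative algorithms on such matrices have, over any fixed time horizon, a limit that depends only on the spectrum. For \eqref{eq:sde} the limit is a nonlinear stochastic equation with memory. Its long-time behavior has been analyzed at high temperature \cite{FMWW}. In the glassy phase one cannot appeal to rapid mixing, and the predictions above have, to our knowledge, been open even for the Sherrington--Kirkpatrick (SK) model.

In this paper we prove these predictions, without solving the mean-field equation.
\begin{enumerate}
\item At every temperature, the average of $x(t)$ over a long late window solves the TAP equations and satisfies Plefka's stability inequality (Theorem~\ref{thm:tap}).
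\item If the inequality stays strict, this solution is the replica symmetric one computed by memory-free AMP. In every other case the solution is marginal (Theorem~\ref{thm:marginal}).
\item For rotationally invariant $J$, the first statement holds from any initial condition, on all time scales, and in equilibrium (Theorem~\ref{thm:haar}).
\end{enumerate}

\subsection{Notation}
For $v\in\R^N$ we write $\av v=N^{-1}\sum_iv_i$ and $\|v\|_N^2=\av{v^2}$. Scalar functions and products act on vectors coordinatewise. The Jacobian of $f:\R^N\to\R^N$ is $\nabla f$. We write $\plim_N$ for the limit in probability as $N\to\infty$, $W_p$ for Wasserstein distances, and $Z$ for a standard Gaussian variable. Constants $C$ may change from line to line.

Let $\mu$ be a compactly supported probability measure on $\R$ that is not a point mass, with mean $\bar\lambda$ and right endpoint $\lambda_+$. Its Cauchy transform and $R$-transform are
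\[
G(\lambda)=\int\frac{\mu(dt)}{\lambda-t}\quad(\lambda\ge\lambda_+),\qquad R(\chi)=G^{-1}(\chi)-\frac1\chi\quad(0<\chi\le G(\lambda_+),\ \chi<\infty).
\]
The function $R$ is strictly increasing, with values in $[\bar\lambda,\lambda_+]$.

\subsection{Main Results}
We use the version of the semi-random class introduced in \cite{DSL}.

\begin{definition}[Semi-random matrices]\label{def:semi}
A sequence of symmetric matrices is \emph{semi-random} with spectral law $\mu$ if it has the law of $SJ_0S$. Here $S$ is diagonal with independent uniform signs, and $J_0$ is independent of $S$ and almost surely satisfies the following conditions.
\begin{enumerate}
\item $\|J_0\|_{\rm op}$ is bounded, the empirical spectral law of $J_0$ converges to $\mu$, and $\lambda_{\max}(J_0)\to\lambda_+$.
\item For all $k\ge1$ and $\epsilon>0$, the entries of $J_0^k-N^{-1}\Tr(J_0^k)I$ are uniformly $O(N^{-1/2+\epsilon})$.
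\end{enumerate}
\end{definition}

\begin{assumption}\label{ass}
We have $U'(x)=\kappa x-u(x)$, where $\kappa>\lambda_+$ and $u$ is bounded together with all its derivatives. Moreover $\int(\lambda_+-t)^{-2}\mu(dt)=\infty$.
\end{assumption}

Assumption~\ref{ass} is in force throughout. It contains no smallness condition, and $U$ may have arbitrarily deep wells. The condition on $\mu$ holds if there is an atom or a square-root edge at $\lambda_+$.

\paragraph{The TAP equations.}
For $a\in\R$ and $V\in[\bar\lambda,\lambda_+]$, consider the single-site law
\[
p_{a,V}(dx)\propto\exp\big(ax+\tfrac V2x^2-U(x)\big)\,dx .
\]
This is a Gaussian law tilted by a Lipschitz function. Its mean is therefore $a/(\kappa-V)+O(1)$, its centered moments are bounded uniformly in $(a,V)$, and its variance lies in a fixed interval $[\chi_-,\chi_+]\subset(0,\infty)$. We call $\chi$ \emph{admissible} if it lies in this interval and $\chi\le G(\lambda_+)$.

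For admissible $\chi$ put $V=R(\chi)$, and let $M(a)$ be the mean of $p_{a,V}$. Then $M'(a)$ is its variance. The TAP equations for a magnetization $m\in\R^N$ and its cavity field $a$ are
\begin{equation}\label{eq:tap}
m=M(a),\qquad a=Jm-Vm,\qquad\chi=\av{M'(a)} .
\end{equation}
Plefka's stability condition \cite{Ple} is $\Lambda\le1$, where
\begin{equation}\label{eq:plefka}
\Lambda=R'(\chi)\,\av{M'(a)^2}.
\end{equation}
A solution is \emph{marginal} if $\Lambda=1$.

\begin{definition}[Residual]
For $m,x\in\R^N$ and admissible $\chi$, with $a=Jm-Vm$, set
\[
\Res_\chi(m,x)=\|m-M(a)\|_N+|\chi-\av{M'(a)}|+(\Lambda-1)_+
+W_1\Big(\frac1N\sum_i\delta_{(a_i,x_i)},\ \frac1N\sum_i\delta_{a_i}\otimes p_{a_i,V}\Big).
\]
\end{definition}

A small residual says that $m$ nearly solves \eqref{eq:tap} and nearly satisfies Plefka's condition, and that $x$ has the single-site statistics of the state $m$. We write
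\[
\bar x_{T,\tau}=\frac1\tau\int_T^{T+\tau}x(t)\,dt .
\]

\begin{theorem}[TAP equations]\label{thm:tap}
Let $J$ be semi-random, and let $x(0)\sim\gauss0{\sigma_0^2I}$ be independent of $J$, where $\sigma_0\ge0$. There are windows $\tau(T)\to\infty$ and admissible numbers $\chi(T)$, determined by $(\mu,U,\sigma_0)$, such that $m(T)=\bar x_{T,\tau(T)}$ satisfies
\[
\lim_{T\to\infty}\ \plim_N\ \Res_{\chi(T)}\big(m(T),x(T)\big)=0 .
\]
The window can be chosen to grow more slowly than any prescribed function tending to infinity.
\end{theorem}

Let $a(T)$ be the cavity field of $m(T)$, and let $\Lambda(T)$ be the limit in probability of \eqref{eq:plefka}. The proof shows that this limit exists and depends on $J$ only through $\mu$.

\paragraph{Replica symmetric solutions.}
Put $\lambda=V+1/\chi=G^{-1}(\chi)$ and
\[
\psi(t)=\frac{t-V}{\lambda-t}=\frac1{\chi(\lambda-t)}-1,\qquad g(a)=\frac{M(a)}\chi-a .
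\]
Then $\int\psi\,d\mu=0$, and \eqref{eq:tap} becomes $a=\psi(J)g(a)$ with $\av{g'(a)}=0$. This is the fixed point equation of the memory-free AMP algorithm of \cite{CO,DLS},
\begin{equation}\label{eq:amp}
z^{(t+1)}=\psi(J)\,g(z^{(t)}).
\end{equation}
Write $\|\psi\|$ for the norm in $L^2(\mu)$. Differentiating $G^{-1}$ gives
\begin{equation}\label{eq:Rprime}
\chi^2R'(\chi)=\frac{\|\psi\|^2}{1+\|\psi\|^2},\qquad
1-\Lambda=\frac{1-\|\psi\|^2\av{g'(a)^2}}{1+\|\psi\|^2}+O\big(|\av{g'(a)}|\big).
\end{equation}
If $\lambda=\lambda_+$, then $\|\psi\|=\infty$ and these formulas are read by continuity.

\begin{definition}
A pair $(\chi,q)$ is a \emph{replica symmetric (RS) solution} if $q=\E M(\sigma Z)^2$ and $\chi=\E M'(\sigma Z)$, where $\sigma^2=qR'(\chi)$. It is \emph{stable} if it satisfies the strict de Almeida--Thouless condition $R'(\chi)\E M'(\sigma Z)^2<1$.
\end{definition}

Suppose that $\E g'(\sigma Z)=0$ and $q=\E M(\sigma Z)^2$. Gaussian integration by parts gives $\E g(\sigma Z)^2=q/\chi^2-\sigma^2$. The equation $\sigma^2=qR'(\chi)$ and the stability condition are then equivalent to
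\begin{equation}\label{eq:rs}
\sigma^2=\|\psi\|^2\,\E g(\sigma Z)^2\qquad\text{and}\qquad\|\psi\|^2\,\E g'(\sigma Z)^2<1 .
\end{equation}

\begin{theorem}[Marginal stability]\label{thm:marginal}
In the setting of Theorem~\ref{thm:tap}, suppose that $T_k\to\infty$ and $\limsup_k\Lambda(T_k)<1$. Then there is a stable RS solution $(\chi,q)$ such that, along a subsequence, $\chi(T_k)\to\chi$ and
\[
\lim_{t\to\infty}\ \limsup_{k\to\infty}\ \plim_N\ \|a(T_k)-z^{(t)}\|_N=0 .
\]
Here $z^{(t)}$ is the iteration \eqref{eq:amp}, started from an independent $z^{(0)}\sim\gauss0{qR'(\chi)I}$. In particular, if there is no stable RS solution, then
\[
\lim_{T\to\infty}\Lambda(T)=1 .
\]
\end{theorem}

\begin{remark}\label{rem:even}
If $U$ is even, every stable RS solution has $q=0$. Indeed $g$ is odd, so the Gaussian Poincar\'e inequality gives $\E g(\sigma Z)^2\le\sigma^2\E g'(\sigma Z)^2$, and \eqref{eq:rs} forces $\sigma=0$. Thus in zero field the dynamics is asymptotically either unmagnetized or marginal.
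\end{remark}

We call $J$ \emph{rotationally invariant} if $J=ODO^{\mathsf T}$, where $O$ is Haar orthogonal and $D$ is a deterministic diagonal matrix satisfying condition 1 of Definition~\ref{def:semi}.

\begin{theorem}[All initial conditions and all time scales]\label{thm:haar}
Let $J$ be rotationally invariant, and fix $\epsilon\in(0,1)$ and $C_0$. There is $L$, independent of $N$, such that the following holds with probability tending to one over $J$. Take any initial law with $\E\|x(0)\|_N^2\le C_0$ and any $t_0\ge0$, both possibly depending on $N$ and $J$. Let $T$ be uniform on $[t_0,t_0+L]$. Then, with probability at least $1-\epsilon$,
\[
\min_{1/\epsilon\le\tau\le L}\ \min_\chi\ \Res_\chi\big(\bar x_{T,\tau},x(T)\big)\le\epsilon .
\]
\end{theorem}

If $x(0)\sim\pi$, stationarity lets us take $T=0$. So at every temperature a typical sample from the Gibbs measure belongs to a TAP state, which is recovered by averaging the dynamics over a time independent of $N$.

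\begin{remark}[Scope]
The theorems give no rate in $T$, and they do not identify the energy of the marginal states. When a stable RS solution exists, Theorem~\ref{thm:marginal} alone does not say which alternative occurs. Ising spins are treated below through the Langevin dynamics of an auxiliary field. We do not treat Glauber dynamics, or the equilibrium measure of deterministic models.
\end{remark}

\subsection{Examples of Semi-random Matrices}
\paragraph{Example 1.} Let $\Psi$ be a symmetric orthogonal matrix whose entries are $O(N^{-1/2+\epsilon})$ for every $\epsilon>0$. Since $\Psi^2=I$, every nonconstant function of $S\Psi S$ is semi-random. This covers the Walsh--Hadamard matrix and the sine matrix
\begin{equation}\label{eq:sine}
\Psi_{ij}=\frac2{\sqrt{2N+1}}\sin\frac{2\pi ij}{2N+1}.
\end{equation}

\paragraph{Example 2.} Rotationally invariant matrices are semi-random. So are matrices with delocalized, sign and permutation invariant eigenvectors and a spectrum as in condition 1. Both facts follow by applying \cite[Lemma 2]{DLS} to each power. The GOE is covered by conditioning on its eigenvalues.

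\section{Applications to Mean-Field Ising Models}

\subsection{Background}
Consider the measure on $\{\pm1\}^N$ proportional to $\exp(\frac\beta2\sigma^{\mathsf T}\Psi\sigma+\theta\sum_i\sigma_i)$, where $\beta>0$. Let $\xi$ be the limiting spectral law of $\Psi$, with $R$-transform $R_\xi$. The TAP equations of Parisi and Potters \cite{PP} and their stability parameter are
\begin{gather}
\sm=\tanh\big(\theta+\beta\Psi\sm-\beta R_\xi(\beta-\beta q)\,\sm\big),\qquad q=\|\sm\|_N^2,\label{eq:ising}\\
\Lambda_{\rm Is}=\beta^2R_\xi'(\beta-\beta q)\,\av{(1-\sm^2)^2}.\notag
\end{gather}
A number $q$ is a stable RS solution of this model if, with $\sigma_q^2=\beta^2qR'_\xi(\beta-\beta q)$,
\begin{equation}\label{eq:isingrs}
q=\E\tanh^2(\theta+\sigma_qZ),\qquad\beta^2R_\xi'(\beta-\beta q)\,\E\cosh^{-4}(\theta+\sigma_qZ)<1 .
\end{equation}

Fix $c>\beta\limsup\|\Psi\|_{\rm op}$ and put $A=cI+\beta\Psi$. The Ising measure is the $\sigma$-marginal of the density proportional to $\exp(-\frac12x^{\mathsf T}A^{-1}x+\sum_i(x_i+\theta)\sigma_i)$. The $x$-marginal is the measure $\pi$ with
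\[
J=-A^{-1},\qquad U(x)=-\log\cosh(x+\theta).
\]
Here $\kappa=0>\lambda_+$. We run \eqref{eq:sde} for this pair. Given $x$, the spins have means $\tanh(x+\theta)$, so the Ising magnetization at time $T$ is
\[
\sm(T)=\frac1{\tau(T)}\int_T^{T+\tau(T)}\tanh(x(t)+\theta)\,dt .
\]
For the sine matrix $J=(\beta\Psi-cI)/(c^2-\beta^2)$, so \eqref{eq:sde} is a system of soft spins coupled by the sine matrix itself.

\subsection{Consequences of Theorems \ref{thm:tap} and \ref{thm:marginal}}
In this section, limits are taken in probability as $N\to\infty$, and then as $T\to\infty$.

\begin{corollary}\label{cor:ising}
Suppose that $-A^{-1}$ is semi-random and that its spectral law satisfies Assumption~\ref{ass}. For all $\beta$ and $\theta$ there is $q(T)$ such that $(\sm(T),q(T))$ solves \eqref{eq:ising}, with errors tending to zero in $\|\cdot\|_N$ and in absolute value. Moreover $\limsup\Lambda_{\rm Is}(T)\le1$. If $\limsup_k\Lambda_{\rm Is}(T_k)<1$ along some $T_k\to\infty$, then every limit point of $q(T_k)$ satisfies \eqref{eq:isingrs}.
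\end{corollary}

\begin{proof}
Since $V\le\lambda_+<0$, we may put $w=-1/V>0$ and $b=wa$. Then $p_{a,V}$ is the law of $b+w\sigma+\sqrt wZ$, where $\sigma$ is an independent sign with mean $\tanh(b+\theta)$. Hence
\[
M(a)=b+w\tanh(b+\theta),\qquad M'(a)=w+w^2\cosh^{-2}(b+\theta).
\]
Integrate \eqref{eq:sde} over the window and use the moment bound of Lemma~\ref{lem:entropy} below. This gives $\sm=A^{-1}m+o(1)$. Since $b=m-wA^{-1}m$, Theorem~\ref{thm:tap} yields
\[
\sm=\tanh(b+\theta)+o(1),\qquad b=(A-w)\sm+o(1).
\]
Define $1-q=\tilde\chi=(\chi-w)/w^2$. Then $q=\|\sm\|_N^2+o(1)$. Also $\tilde\chi$ is bounded away from zero, because $\|b\|_N$ is bounded.

Put $\tilde\lambda=w+1/\tilde\chi$. Then $\chi=w\tilde\chi\tilde\lambda$ and $\lambda=-1/\tilde\lambda$, so that
\[
(\lambda-J)^{-1}=\tilde\lambda^2(\tilde\lambda-A)^{-1}-\tilde\lambda .
\]
Integrating this identity over the limiting spectrum shows that the Cauchy transform of the spectral law of $A$ equals $\tilde\chi$ at $\tilde\lambda$. Thus $w=c+\beta R_\xi(\beta\tilde\chi)$, which proves \eqref{eq:ising}.

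Let $\tilde\psi$ and $\tilde g$ be the analogues of $\psi$ and $g$ formed from $A$, $\tilde\chi$ and $\tanh(\cdot+\theta)$. The formulas above give
\[
\psi(-1/t)=\frac{\tilde\lambda}w\tilde\psi(t),\qquad g(a)=\frac1{\tilde\lambda}\tilde g(wa).
\]
So \eqref{eq:rs} for $(\psi,g,\sigma)$ is equivalent to \eqref{eq:rs} for $(\tilde\psi,\tilde g,w\sigma)$, which gives \eqref{eq:isingrs}. By \eqref{eq:Rprime}, $1-\Lambda$ and $1-\Lambda_{\rm Is}$ agree up to an error $o(1)$ and a factor bounded away from $0$ and $\infty$. Theorems~\ref{thm:tap} and \ref{thm:marginal} now give the remaining claims.
\end{proof}

\begin{corollary}[SK model]\label{cor:sk}
Let $\Psi$ be a GOE matrix with limiting spectrum $[-2,2]$. Suppose that $(\beta,\theta)$ lies on or beyond the de Almeida--Thouless line. That is, every solution of $q=\E\tanh^2(\theta+\beta\sqrt qZ)$ has $\beta^2\E\cosh^{-4}(\theta+\beta\sqrt qZ)\ge1$. Then $\sm(T)$ asymptotically solves the TAP equations and
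\[
\beta^2\av{(1-\sm(T)^2)^2}\longrightarrow1 .
\]
This applies in particular when $\theta=0$ and $\beta\ge1$. If $\theta=0$ and $\beta<1$, then $q(T)\to0$.
\end{corollary}

\begin{proof}
Here $R_\xi(x)=x$. Apply Corollary~\ref{cor:ising} and Remark~\ref{rem:even}, and note that $\Lambda_{\rm Is}\le\beta^2$.
\end{proof}

For the sine model the solution $q=0$ is stable at every temperature. A further argument shows that the dynamics fails to reach it when $\beta$ is large.

\begin{corollary}[The sine model is a marginal glass]\label{cor:sine}
Let $\Psi$ be the deterministic matrix \eqref{eq:sine}, and let $\theta=0$. The conclusions of Corollary~\ref{cor:ising} hold for every $\beta$, with $R_\xi(x)=(\sqrt{1+4x^2}-1)/(2x)$. If $\beta>4\sqrt{15}$, then
\[
\liminf_{T\to\infty}q(T)>0\qquad\text{and}\qquad\lim_{T\to\infty}\Lambda_{\rm Is}(T)=1 .
\]
\end{corollary}

\begin{proof}
Since $U$ is even, $Sx(t)$ follows the dynamics with couplings $S\Psi S$. The quantities in the statement are invariant under this change, so Corollary~\ref{cor:ising} applies. All limits depend only on $\xi$. We may therefore compute them for a Haar conjugate $\Psi$ of a diagonal matrix with equally many entries $\pm1$.

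For a fixed sign vector $\sigma$, the variable $(1+\sigma^{\mathsf T}\Psi\sigma/N)/2$ has the Beta$(N/4,N/4)$ law. So for $e\in(0,1)$ the event $\sigma^{\mathsf T}\Psi\sigma\ge eN$ has probability $(1-e^2)^{N/4+o(N)}$. A union bound gives, with high probability,
\begin{equation}\label{eq:ground}
\max_\sigma\ \sigma^{\mathsf T}\Psi\sigma/N\le\sqrt{15}/4+o(1).
\end{equation}

Suppose that $\limsup_k\Lambda_{\rm Is}(T_k)<1$. By Theorem~\ref{thm:marginal} and Remark~\ref{rem:even}, $q(T_k)\to0$ and $a(T_k)\to0$. By Theorem~\ref{thm:tap}, the empirical law of $x=x(T_k)$ approaches the law of $\pm w+\sqrt wZ$ with a uniform sign, where $w=c+\beta R_\xi(\beta)$. In particular $\av{x\tanh x}\to w$.

Given $x$, let $\sigma$ have independent coordinates $\pm1$ with means $\tanh x_i$. Apply \eqref{eq:ibp} below to the vector field $A\tanh x$, along the subsequence of $N$ provided by Lemma~\ref{lem:entropy}. This gives
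\[
\frac1N\E\,\sigma^{\mathsf T}A\sigma=\frac1N\E\Big[(\tanh x)^{\mathsf T}A\tanh x+\sum_iA_{ii}(1-\tanh^2x_i)\Big]=\E\av{x\tanh x}+o(1).
\]
Hence $\E\,\sigma^{\mathsf T}\Psi\sigma/N\to R_\xi(\beta)$. Since $R_\xi(4\sqrt{15})=\sqrt{15}/4$, this contradicts \eqref{eq:ground} when $\beta>4\sqrt{15}$. Therefore $\Lambda_{\rm Is}(T)\to1$. Finally, $\Lambda_{\rm Is}\le\beta^2R_\xi'(\beta-\beta q)$ and $\beta^2R_\xi'(\beta)<1/2$, so $q(T)$ stays away from zero.
\end{proof}

The constant $4\sqrt{15}$ is the point where the annealed entropy of the random orthogonal model vanishes. The dynamical transition is predicted to occur at a smaller value of $\beta$ \cite{MPR}.

\section{Related Work}

\paragraph{Universality.}
Semi-random matrices were introduced in \cite{DLS}, which analyzes \eqref{eq:amp} for a fixed number of steps. Algorithms with memory are treated in \cite{DSL,WZF}, and certain fully deterministic matrices in \cite{GJKP}. We use the state evolution theorem of \cite{DSL} as an input.

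\paragraph{TAP equations.}
For the SK model at high temperature see \cite{Tal,Cha,Bol}. Chatterjee \cite{Cha} identifies the law of the local fields by Stein's method, and our proof also ends with a Stein identity. For rotationally invariant couplings, Fan, Li and Sen \cite{FLS} proved the equations at sufficiently high temperature. At low temperature, equations for the equilibrium states of Gaussian mixed $p$-spin models are obtained in \cite{AJ,CPS}. Those results use the Parisi theory of the Gibbs measure, and they do not concern dynamics.

\paragraph{Dynamics.}
The mean-field limit of \eqref{eq:sde} goes back to \cite{SZ,BG}. Marginality of the long-time dynamics was predicted in \cite{SZ,CK93,CK94}, and its connection with the TAP equations was developed in \cite{Bir}. The closest rigorous work is that of Fan, Misiakiewicz, Wang and Wen \cite{FMWW}. They derive the mean-field limit for rotationally invariant couplings and analyze it at high temperature. They obtain the replica symmetric free energy, also for semi-random and deterministic couplings.

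Low-temperature results are known for spherical models. They include aging in the quadratic case \cite{BDG} and the threshold energy as the temperature tends to zero \cite{Sel}. Huang and Sellke \cite{HS} show that low-degree algorithms, and spherical Langevin dynamics, do not find strictly stable local optima of the Hamiltonian. Their principle is that a procedure depending continuously on its randomness cannot move between isolated solutions. It also underlies our proof of Theorem~\ref{thm:marginal}.

\paragraph{Methods.}
The use of entropy dissipation to identify long-time limits is due to Holley \cite{Hol}. It has recently been applied to slowly mixing chains in \cite{LMRRW}. We express covariances through the linearized flow, as in \cite{HSj}, and we use the standard expansion of a resolvent into alternating centered words from free probability.

\section{Proof Outline}
The proof has three steps.
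\begin{itemize}
\item[(i)] Only $O(N)$ free energy can be dissipated in total. At late times the system is therefore stationary and reversible on bounded time windows, however far it is from $\pi$.
\item[(ii)] In such a local equilibrium we split $x$ into a frozen part $m$ and a fluctuation $y$. Freeness of $J$ from diagonal matrices gives an identity for the Laplace transform of the linear response at large argument. By reversibility this transform is the resolvent of a self-adjoint operator, so the identity continues analytically down to zero. There it yields the TAP equations. Monotonicity of the same resolvent yields $\Lambda\le1$.
\item[(iii)] If $\Lambda<1$, forgetting the randomness at a small fraction of the sites changes the cavity field by an almost Gaussian vector. Summing over groups of sites shows that the whole cavity field is Gaussian, which is the RS case.
\end{itemize}

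Step (i) is standard. Given $J$, let $\nu_t$ be the law of $x(t)$, and put $\sI(t)=N^{-1}\int|\nabla\log(d\nu_t/d\pi)|^2d\nu_t$. Integration by parts and the Cauchy--Schwarz inequality give, for a smooth vector field $F$ of polynomial growth with a derivative of polynomial growth,
\begin{equation}\label{eq:ibp}
\frac1N\Big|\E_{\nu_t}\big[\operatorname{div}F+F\cdot(Jx-U'(x))\big]\Big|\le\big(\sI(t)\,\E_{\nu_t}\|F\|_N^2\big)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:entropy}
Suppose that $\|J\|_{\rm op}\le C_0$, $\lambda_{\max}(J)\le\kappa-1/C_0$ and $\E\|x(0)\|_N^2\le C_0$. Then, with $C$ independent of $N$,
\[
\sup_t\E\|x(t)\|_N^2\le C,\qquad\int_1^\infty\sI(t)\,dt\le C,\qquad\sI(t+r)\le e^{Cr}\sI(t).
\]
If $J$ is random, then $\lim_{T\to\infty}\limsup_N\E_J\,\sI(T)=0$ along some subsequence of $N$.
\end{lemma}

\begin{proof}
The first bound follows from It\^o's formula, since $u$ is bounded. It holds for $\pi$ as well. The Hessian of $\log\pi$ is bounded. Hence $D(\nu_1\|\pi)\le CW_2^2(\nu_0,\pi)\le CN$ by the regularization inequality of \cite{BGL}, and the third bound follows from the Bakry--\'Emery gradient estimate \cite{BaGL}. The second bound follows from $\frac d{dt}D(\nu_t\|\pi)=-N\sI(t)$.

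For the last claim, choose a subsequence along which $\E_J\int_k^{k+1}\sI$ converges for every integer $k\ge1$. The limits are summable, and $\sI(T)\le C\int_k^{k+1}\sI$ for $T\in[k+1,k+2]$.
\end{proof}

Step (ii) is carried out for rotationally invariant matrices. They are free from all diagonal matrices at once.

\begin{lemma}\label{lem:free}
Let $J$ be rotationally invariant. There are sets $\cJ_N$ of matrices with the spectrum of $J$, with $\mathbb P(J\in\cJ_N)\to1$, that have the following property. For all polynomials $p_1,\dots,p_k$ with $\int p_i\,d\mu=0$,
\[
\sup_{J\in\cJ_N}\ \sup_{D_1,\dots,D_k}\ \frac1N\big|\Tr\big(D_1p_1(J)\cdots D_kp_k(J)\big)\big|\longrightarrow0 .
\]
The inner supremum is over diagonal matrices of norm at most one with $\Tr D_2=\dots=\Tr D_k=0$.
\end{lemma}

\begin{proof}
For any deterministic sequence of such $D_i$, the expected normalized trace tends to zero by asymptotic freeness \cite{Voi,CS}. So it tends to zero uniformly in the $D_i$. The normalized trace is a $C/\sqrt N$-Lipschitz function of $O$, which may be taken in $SO(N)$. It deviates from its mean by $\epsilon$ with probability at most $2e^{-c\epsilon^2N^2}$ \cite[Section 4.4]{AGZ}. An $\epsilon$-net of the $D_i$ in operator norm has $e^{O(N)}$ elements, so a union bound applies. A diagonal argument over the centered monomials defines $\cJ_N$.
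\end{proof}

\begin{proposition}[Local equilibria are TAP states]\label{prop:local}
For all $\epsilon>0$ and $C_0$ there is $n$ with the following property. Let $T\ge1$, $N\ge e^{nT}$ and $J\in\cJ_N$. Let $x(0)\sim\gauss{x_*}{\sigma_0^2I}$ with $\|x_*\|_N^2+\sigma_0^2\le C_0$. If $\sI(T)\le1/n$, then there are $\tau\in[1/\epsilon,n]$ and an admissible $\chi$ such that $\E\Res_\chi(\bar x_{T,\tau},x(T))\le\epsilon$.
\end{proposition}

Section~\ref{sec:local} proves Proposition~\ref{prop:local}. Section~\ref{sec:model} constructs the $N=\infty$ limit shared by all semi-random matrices, and deduces Theorems~\ref{thm:tap} and \ref{thm:haar}. Section~\ref{sec:marginal} carries out step (iii).

\section{Proof of Proposition \ref{prop:local}}\label{sec:local}
Suppose that the proposition fails, and choose a counterexample for each $n$. Fix a nonprincipal ultrafilter on the integers. All limits in $n$ are taken along it. It suffices to find an admissible $\chi$ with
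\begin{equation}\label{eq:goal}
\lim_{\tau\to\infty}\lim_n\E\Res_\chi(\bar x_{T,\tau},x(T))=0 .
\end{equation}
Subtracting $\bar\lambda$ from both $J$ and $\kappa$ changes neither the dynamics nor the residual, so we assume $\bar\lambda=0$. Let $P_t$ and $\cL$ be the semigroup and generator of \eqref{eq:sde}.

We record two facts about empirical averages. Let $\phi$ be a smooth Lipschitz functional of a scalar path on a bounded time interval, and put $H_s=N^{-1}\sum_i\phi(x_i(T+s+\cdot))$. Uniformly for bounded $s$,
\begin{equation}\label{eq:conc}
\operatorname{Var}H_s\to0,\qquad\E H_s-\E H_0\to0 .
\end{equation}
For the first claim, the drift is Lipschitz. So $H_s$ is a $Ce^{CT}/\sqrt N$-Lipschitz function of the Gaussian data, and $N\ge e^{nT}$. For the second, $\E[H_s\,|\,x(T+s)]$ is a fixed function of $x(T+s)$ whose gradient is $O(N^{-1/2})$. Applying \eqref{eq:ibp} to this gradient gives $|\frac d{ds}\E H_s|\le C\sI(T+s)^{1/2}$. This tends to zero by Lemma~\ref{lem:entropy}.

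\subsection{The Stationary Limit}
An \emph{observable} is a sequence of $C^2$ maps $f:\R^N\to\R^N$, indexed by $n$. We require $\|f(0)\|_N$ and $\sup\|\nabla f\|_{\rm op}$ to be bounded in $n$, and the second derivatives to be bounded for each $n$. An observable is \emph{bounded} if its coordinates are uniformly bounded. The identity map is denoted by $x$. With all maps evaluated at $x(T)$, define
\[
\ip fh=\lim_n\E\av{fh},\qquad\ntr X=\lim_n\frac1N\E\Tr X,\qquad\cE(f,h)=\ntr(\nabla h\,\nabla f^{\mathsf T}).
\]
Let $\cH$ be the Hilbert space obtained by completing the observables modulo null vectors. The matrix $J$ acts on $\cH$ as a bounded self-adjoint operator. Scalar functions with bounded first and second derivatives also act on $\cH$.

The Jacobian of the flow has norm at most $e^{Ct}$, so $P_t$ maps observables to observables. It commutes with $J$. Applying \eqref{eq:ibp} to $F=(\nabla h)^{\mathsf T}f$ gives
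\begin{equation}\label{eq:dirichlet}
\lim_n\E\av{f\,\cL h}=-\cE(f,h).
\end{equation}
The error before the limit is at most $C\sI(T)^{1/2}$, where $C$ depends only on $\E\|f\|_N^2$ and the Lipschitz constant of $h$. Differentiating $\E\av{P_sf\,P_{t-s}h}$ in $s$ therefore shows that $P_t$ is symmetric. By Jensen's inequality, and by \eqref{eq:ibp} at the times in $[T,T+t]$,
\[
\|P_tf\|^2\le\lim_n\E\|f(x(T+t))\|_N^2=\|f\|^2 .
\]
Also $\|P_tf-f\|=O(\sqrt t)$ as $t\to0$. Thus $P_t$ is a strongly continuous semigroup of self-adjoint contractions on $\cH$. We keep the symbol $\cL$ for its generator.

\paragraph{Frozen elements.}
Call the elements of $\ker\cL$ \emph{frozen}. For an observable $f$, the average $f_t=t^{-1}\int_0^tP_rf\,dr$ converges as $t\to\infty$ to the projection of $f$ on $\ker\cL$. By \eqref{eq:dirichlet} it satisfies $\cE(f_t,f_t)\le2\|f\|^2/t$. Hence
\begin{equation}\label{eq:approx}
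\text{every frozen $\zeta$ is a limit of observables $\zeta_k$ with $\cE(\zeta_k,\zeta_k)\to0$.}
\end{equation}
Let $m$ be the projection of $x$ on $\ker\cL$, and choose $m_k\to m$ as in \eqref{eq:approx}. Put
\[
y=x-m,\qquad\eta=Jy .
\]
Both are orthogonal to $\ker\cL$.

\paragraph{The probability space.}
The bounded observables form a commutative algebra with the state $f\mapsto\ip f1$. Their closure in $\cH$ is therefore $L^2(\Omega)$ for a probability space $\Omega$, which describes a uniformly chosen site. We write $\E_\Omega$ for its expectation.

The restriction of $P_t$ to $L^2(\Omega)$ is a symmetric Markov semigroup. Its invariant functions form $L^2(\cI)$ for a $\sigma$-field $\cI$, and multiplication by a bounded $\cI$-measurable function commutes with $P_t$. For such a function $\zeta$, the approximants in \eqref{eq:approx} can be taken uniformly bounded.

The space $\cH$ may be larger than $L^2(\Omega)$, because a vector can carry part of its norm on $o(N)$ coordinates. Let $\vartheta_K$ be a smooth, bounded, odd function that is the identity on $[-K,K]$, with $0\le\vartheta_K'\le1$ and bounded derivatives. For $f\in\cH$, the truncations $\vartheta_K(f)$ converge to the projection of $f$ on $L^2(\Omega)$. When we treat $f$ as a random variable, we mean this projection. Frozen elements give $\cI$-measurable variables.

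\begin{lemma}\label{lem:ui}
The elements $y$ and $\eta$ belong to $L^2(\Omega)$.
\end{lemma}

\begin{proof}
Put $y_K=y-\vartheta_K(y)$. This is the limit as $k\to\infty$ of the observables $(\mathrm{id}-\vartheta_K)(x-m_k)$. By the chain rule and Chebyshev's inequality, their Dirichlet forms are at most $C/K^2+o_k(1)$. For observables $f$ and $h$, \eqref{eq:dirichlet} gives $\ip f{h-P_th}=\cE(f,\int_0^tP_rh\,dr)$. Hence $\ip{y_K}{h-P_th}\to0$ as $K\to\infty$.

The vectors $h-P_th$ span a dense subspace of $(\ker\cL)^\perp$, and $\|y_K\|\le\|y\|$. It follows that $\|y_K\|^2\le\ip{y_K}y\to0$. The same proof applies to $\eta$.
\end{proof}

\subsection{A Cavity Identity}
For $z>0$ put
\[
\sS_z=-\cL(z-\cL)^{-1},\qquad r_z=\ip x{\sS_zx}.
\]
The operators $\sS_z$ are nonnegative. As $z\downarrow0$ they increase to the projection on $(\ker\cL)^\perp$. For large $z$, the integral $h_z=\int_0^\infty e^{-zt}P_tx\,dt$ is an observable. By \eqref{eq:dirichlet},
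\begin{equation}\label{eq:Sz}
\ip f{\sS_zx}=\cE(f,h_z)\qquad\text{for every observable }f .
\end{equation}
In particular $r_z=\ntr\nabla h_z\sim1/z$ as $z\to\infty$. So $y\ne0$, and $r_z$ is positive and strictly decreasing.

\begin{lemma}\label{lem:cavity}
For large $z$, put $V_z=R(r_z)$ and $\lambda_z=V_z+1/r_z$. Then for every bounded observable $f$ and every polynomial $p$,
\begin{equation}\label{eq:cavity}
\ntr\big[\diag(f)(J-V_z)\,\nabla h_z\,p(J)\big]=\E_\Omega[f]\int\frac{t-V_z}{\lambda_z-t}\,p(t)\,\mu(dt).
\end{equation}
The integral equals $0$ for $p=1$, and equals $V_z$ for $p(t)=t$.
\end{lemma}

\begin{proof}
Let $D(t)=\diag U''(x(T+t))$. The Jacobian $\Phi(t,s)$ of the flow from time $T+s$ to time $T+t$ solves $\partial_t\Phi=(J-D(t))\Phi$. We have $\nabla h_z=\int_0^\infty e^{-zt}\E[\Phi(t,0)\,|\,x(T)]\,dt$.

\emph{Step 1: An algebra of kernels.} Consider matrix-valued kernels $k(t,s)$, $0\le s\le t$, with the product $\int_s^tk(t,r)k'(r,s)\,dr$. Adjoin the constant matrices as multiples of the identity operator. For a large constant $z_*$, use the submultiplicative norm
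\[
\|k\|=\int_0^\infty e^{-z_*r}\sup\|k(s+r,s)\|_{\rm op}\,dr,
\]
where the supremum is over $s$, $n$ and all realizations. The diagonal kernel $\mathbf d(t,s)=\exp(-\int_s^tD)$ has norm $O(1/z_*)$, and $\Phi=\mathbf d+\mathbf dJ\Phi$.

Let $\mathbf V$ be a deterministic scalar convolution kernel with $\|\mathbf V\|\le1$. Put $\mathbf X=(1-\mathbf d\mathbf V)^{-1}\mathbf d$. This kernel is diagonal. Its $i$th entry at $(t,s)$ is a Lipschitz functional of the path of $x_i$ on $[T+s,T+t]$, and the functional depends on $(t,s)$ only through $t-s$. By \eqref{eq:conc} there is a deterministic scalar convolution kernel $\mathbf R=\mathbf R[\mathbf V]$ such that $\mathbf X^\circ=\mathbf X-\mathbf R$ satisfies
\begin{equation}\label{eq:centered}
\E\big|N^{-1}\Tr\mathbf X^\circ(t,s)\big|\to0\qquad\text{uniformly for bounded }s\le t .
\end{equation}

The map $\mathbf V\mapsto\mathbf R[\mathbf V]$ has values of norm $O(1/z_*)$ and Lipschitz constant $O(1/z_*^2)$. Near zero, $R$ is a convergent power series without constant term. For large $z_*$, the contraction principle therefore gives $\mathbf V$ with $\mathbf V=R(\mathbf R[\mathbf V])$. We fix this choice.

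\emph{Step 2: Expansion into centered words.} Put
\[
\mathbf W=(J-\mathbf V)\Phi,\qquad\mathbf P=(J-\mathbf V)\big(1-\mathbf R(J-\mathbf V)\big)^{-1}.
\]
The definition of $R$ is equivalent to the power series identity
\[
\int\frac{t-R(r)}{1-r(t-R(r))}\,\mu(dt)=0 .
\]
Since $J$, $\mathbf R$ and $\mathbf V$ commute, it follows that
\begin{equation}\label{eq:Pseries}
\mathbf P=\sum_{j\ge1}\Big(J^j-\int t^j\mu(dt)\Big)\mathbf c_j .
\end{equation}
Here the $\mathbf c_j$ are scalar convolution operators, and the series converges absolutely.

From $\Phi=\mathbf X+\mathbf X\mathbf W$ we get $(1-\mathbf R(J-\mathbf V))\Phi=\mathbf X+\mathbf X^\circ\mathbf W$. Thus $\mathbf W=\mathbf P(\mathbf X+\mathbf X^\circ\mathbf W)$. Since $\|\mathbf X^\circ\|=O(1/z_*)$, iteration gives the absolutely convergent series
\begin{equation}\label{eq:Wseries}
\mathbf W=\mathbf P\mathbf R+\sum_{k\ge1}(\mathbf P\mathbf X^\circ)^k(1+\mathbf P\mathbf R).
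\end{equation}

\emph{Step 3: Traces.} Let $F$ be any random diagonal matrix of bounded norm. Insert \eqref{eq:Pseries} and \eqref{eq:Wseries} into $\ntr[F\,\mathbf W(t,0)\,p(J)]$. The terms with $k\ge1$ are time integrals of normalized traces of words
\[
F\,p_1(J)X^\circ_1\cdots p_k(J)X^\circ_k\,p_{k+1}(J).
\]
Here $p_1,\dots,p_k$ are centered polynomials, and the $X_i^\circ$ are values of $\mathbf X^\circ$.

Split $p_{k+1}$ into a centered polynomial and a constant. The centered part contributes zero in the limit, by Lemma~\ref{lem:free} and \eqref{eq:centered}. So does the constant, once $X_k^\circ$ is merged with $F$ by cyclicity of the trace. In the remaining term $\mathbf P\mathbf R$, Lemma~\ref{lem:free} with $k=1$ factors the trace into the trace of $F$ and an integral against $\mu$.

Now take Laplace transforms at $z>z_*$. Convolution kernels become scalars. We obtain \eqref{eq:cavity}, with $r_z$ replaced by the transform $\hat{\mathbf R}(z)$. The case $p=1$ of the trace computation also gives $\ntr(\mathbf X\mathbf W)(t,0)=0$. Hence $\ntr\,\Phi(t,0)=\mathbf R(t)$, and so $\hat{\mathbf R}(z)=r_z$. The two stated values of the integral follow from $G(\lambda_z)=r_z$ and $\bar\lambda=0$.
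\end{proof}

\subsection{Continuation to Zero}
The expansion above requires $z$ to be large. The next lemma removes this restriction. Put $\chi=\|y\|^2$.

\begin{lemma}\label{lem:zero}
We have $\chi\le G(\lambda_+)$. Put $V=R(\chi)$, and put $V_z=R(r_z)$ for all $z>0$. For every $z>0$ and every bounded smooth $\phi$ with bounded derivatives,
\begin{equation}\label{eq:two}
\E_\Omega\big[\phi(y)\,\sS_z(\eta-V_zy)\,\big|\,\cI\big]=0,\qquad
\E_\Omega\big[\eta\,\sS_z(\eta-V_zy)\,\big|\,\cI\big]=V_z .
\end{equation}
These identities also hold at $z=0$, with $\sS_0$ acting as the identity on $y$ and $\eta$, and with $V_0=V$.
\end{lemma}

\begin{proof}
First let $z$ be large. Let $\zeta$ be bounded and $\cI$-measurable, with bounded approximants $\zeta_k$ as in \eqref{eq:approx}. The Jacobian of $f=\zeta_k\phi(x-m_k)$ is $\diag(\zeta_k\phi'(x-m_k))$ plus an error. The normalized Frobenius norm of the error tends to zero as $k\to\infty$. By \eqref{eq:Sz}, and by \eqref{eq:cavity} with $p=1$,
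\[
\ip f{(J-V_z)\sS_zx}=\ntr\big[(J-V_z)\nabla h_z\nabla f^{\mathsf T}\big]=o_k(1).
\]
Since $(J-V_z)\sS_zx=\sS_z(\eta-V_zy)$, this is the first identity.

For the second, take $f=\zeta_k\vartheta_K(Jx-Jm_k)$ and use \eqref{eq:cavity} with $p(t)=t$. The result is $V_z\E_\Omega[\zeta\vartheta_K'(\eta)]+o_k(1)$. Now let $K\to\infty$, using Lemma~\ref{lem:ui}.

Let $\rho_z$ be the positive measure defined by $\int p\,d\rho_z=\ip{p(J)x}{\sS_zx}$. For large $z$, \eqref{eq:cavity} with $f=1$ shows that $\rho_z$ and $\mu(dt)/(\lambda_z-t)$ agree away from the point $V_z$. Both have mass $r_z$, so they are equal. Hence
\begin{equation}\label{eq:rho}
V_z=\frac{\ip{Jx}{\sS_zx}}{r_z},\qquad\Big(V_z+\frac1{r_z}-t\Big)\rho_z(dt)=\mu(dt).
\end{equation}

Use the first formula in \eqref{eq:rho} to define $V_z$ for all $z>0$. Since $\cL$ is self-adjoint and nonpositive, $\sS_z$ is analytic on $(0,\infty)$. Therefore \eqref{eq:two}, tested against $\zeta$, extends to all $z>0$. So does the second formula in \eqref{eq:rho}, tested against polynomials.

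For a polynomial $p$, the bound $\sS_z\le-\cL/z$ gives
\[
\int p^2d\rho_z\le z^{-1}\cE\big(p(J)x,p(J)x\big)=z^{-1}\int p^2d\mu .
\]
So $\rho_z\le\mu/z$. Together with \eqref{eq:rho}, this shows that $\lambda_z=V_z+1/r_z$ is at least $\lambda_++z$, and that $r_z=G(\lambda_z)$. Thus $V_z=R(r_z)$ for every $z>0$. Finally let $z\downarrow0$. Then $r_z\uparrow\chi$, $\sS_zy\to y$ and $\sS_z\eta\to\eta$.
\end{proof}

\subsection{Completion of the Proof}
Put $a=Jm-Vm$. This is a frozen element.

\paragraph{The single-site law.}
Apply \eqref{eq:dirichlet} with $h=x$ and $f=\zeta_k\phi(x-m_k)$, and let $k\to\infty$. This gives
\[
\E_\Omega\big[\phi(y)(Jx-U'(x))+\phi'(y)\,\big|\,\cI\big]=0 .
\]
We have $Jx=a+Vx+(\eta-Vy)$. The last term drops out by \eqref{eq:two} at $z=0$. Thus
\[
\E_\Omega\big[\phi(y)(a+Vx-U'(x))+\phi'(y)\,\big|\,\cI\big]=0 .
\]
Given $\cI$, the variables $m$ and $a$ are constant, and $x=m+y$. The last display, for a countable dense family of $\phi$, is the Stein identity that characterizes $p_{a,V}$. So the conditional law of $x$ given $\cI$ is $p_{a,V}$.

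Since $\E_\Omega[y|\cI]=0$, we obtain $m=M(a)$ as random variables, and $\E_\Omega[y^2|\cI]=M'(a)$. In particular $\chi=\E_\Omega M'(a)$, so $\chi$ is admissible.

The identity $m=M(a)$ also holds in $\cH$. Indeed, $\cL x=(J-\kappa)x+u(x)$ is orthogonal to $\ker\cL$. So $(\kappa-V)m-a=(\kappa-J)m$ is the frozen part of $u(x)$, and it lies in $L^2(\Omega)$. As $M(a)-a/(\kappa-V)$ is bounded, $m-M(a)$ lies in $L^2(\Omega)$, where it vanishes.

\paragraph{Plefka's inequality.}
Put $v=M'(a)$ and $v_z=\E_\Omega[y\,\sS_zy|\cI]$. Let $\alpha$ be bounded and $\cI$-measurable, and let $f=\eta+\alpha y$. By Lemma~\ref{lem:ui}, the first identity in \eqref{eq:two} extends to $\phi(y)=y$. Hence
\[
\E_\Omega[f\,\sS_zf\,|\,\cI]=V_z+v_z(\alpha+V_z)^2\qquad(z\ge0).
\]
The left side is nonincreasing in $z$, because $\sS_z$ is nonincreasing and commutes with multiplication by $\cI$-measurable functions.

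Choose $\alpha=-V-1/v$, and compare $z>0$ with $z=0$. With $\Delta=V-V_z+1/v>0$, we get $v_z\Delta^2\le\Delta$. Equivalently,
\[
(V-V_z)\,v\,v_z\le v-v_z .
\]
Taking expectations gives
\[
\frac{R(\chi)-R(r_z)}{\chi-r_z}\,\E_\Omega[v\,v_z]\le1 .
\]
Letting $z\downarrow0$, we conclude that $R'(\chi)\E_\Omega M'(a)^2\le1$.

\paragraph{Time averages.}
By the Markov property, and by \eqref{eq:ibp} at the times in $[T,T+\tau]$,
\[
\lim_n\E\|\bar x_{T,\tau}-m_k(x(T))\|_N^2
=\frac1{\tau^2}\int_0^\tau\!\!\int_0^\tau\ip x{P_{|t-s|}x}\,ds\,dt-\frac2\tau\int_0^\tau\ip{m_k}{P_tx}\,dt+\|m_k\|^2 .
\]
As $\tau\to\infty$ this tends to $\|m-m_k\|^2$. The residual is Lipschitz in its first argument. So to prove \eqref{eq:goal} it is enough to show that $\lim_k\lim_n\E\Res_\chi(m_k(x(T)),x(T))=0$.

The first term of the residual tends to zero because $m=M(a)$ in $\cH$. The other three terms are $W_1$-continuous functions of the empirical law of $(Jm_k-Vm_k,x)$. That law has bounded second moments in expectation, and it concentrates as in \eqref{eq:conc}. It therefore converges to the law of $(a,x)$ on $\Omega$, for which the three terms vanish. This proves \eqref{eq:goal} and the proposition. \qed

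\section{Proof of Theorems \ref{thm:tap} and \ref{thm:haar}}\label{sec:model}

\subsection{The Limiting Model}
We use the following theorem of Dudeja, Sen and Lu \cite{DSL}. It extends the main result of \cite{DLS} to iterations with memory and side information.

\begin{fact}[State evolution]\label{fact:se}
Let $J$ be semi-random. Let $Y^N$ be independent of $J$, with $N$ independent rows distributed as a sub-Gaussian vector $Y$. Let $p_t$ be polynomials with $\int p_t\,d\mu=0$, let $f_t$ be smooth Lipschitz functions, and set $z^t=p_t(J)f_t(z^1,\dots,z^{t-1};Y^N)$.

Let $(Z_t)$ be centered Gaussian and independent of $Y$, with
\[
\E Z_sZ_t=\E[F_sF_t]\int p_sp_t\,d\mu,\qquad F_t=f_t(Z_1,\dots,Z_{t-1};Y).
\]
If $\E Z_sF_t=0$ for all $s<t$, then the empirical law of the rows of $(z^1,\dots,z^t,Y^N)$ converges in $W_2$, in probability, to the law of $(Z_1,\dots,Z_t,Y)$.
\end{fact}

We first move a copy of the signs into the potential. Let $s$ be a vector of independent uniform signs, and write $f_s(a)=sf(sa)$ for a scalar function $f$. The process $s\,x(t)$ solves \eqref{eq:sde} with $J$ conjugated by $\diag(s)$, and with $U'$ replaced by $(U')_s$. The new matrix, noise and initial condition have the same joint law as the old ones, and they are independent of $s$. We work with this equivalent system, in which $M$ and $g$ become $M_s$ and $g_s$.

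The \emph{side information} of a site consists of the following independent variables: a sign $s$, an initial value $x(0)$, a Brownian motion $B$, a standard Gaussian variable used to initialize \eqref{eq:amp}, and an auxiliary label $\ell$ uniform on $[0,1]$. Let $\mathcal A$ be the $\sigma$-field they generate.

\paragraph{Construction.}
Let $\mathcal P$ be the space of centered functions in $L^2(\mu)$. Put $\cG^0=\{0\}$ and $\cN^0=L^2(\mathcal A)$. Given $\cN^k$, enlarge $\cG^k$ to a Gaussian Hilbert space $\cG^{k+1}$ that is independent of $\mathcal A$ and isometric to $\mathcal P\otimes\cN^k$. We choose the isometry to extend the previous one. Then put
\[
\cN^{k+1}=L^2(\mathcal A,\cG^{k+1})\ominus\cG^{k+1},
\]
which contains $\cN^k$.

Let $\cG$ and $\cN$ be the closures of the unions. Let $L^2$ be the space of square integrable functions of $(\mathcal A,\cG)$, and let $\Pi$ be the projection on $\cG$. Then
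\[
L^2=\cN\oplus\cG\cong L^2(\mu)\otimes\cN .
\]
Define $\sJ$ as multiplication by $t$ in the factor $L^2(\mu)$. For a bounded $\psi\in\mathcal P$,
\begin{equation}\label{eq:psi}
\psi(\sJ)f\in\cG\ \text{ and }\ \|\psi(\sJ)f\|=\|\psi\|\|f\|\quad(f\in\cN),\qquad
\|\Pi^\perp\psi(\sJ)f\|\le\|\psi\|\|\Pi f\|\quad(f\in L^2).
\end{equation}
The last bound follows from the first two statements by taking adjoints.

By the contraction principle, the equation
\begin{equation}\label{eq:limitsde}
x(t)=x(0)+\int_0^t\big(\sJ x(r)-(U')_s(x(r))\big)\,dr+\sqrt2B(t)
\end{equation}
has a unique continuous solution in $L^2$.

\begin{lemma}\label{lem:model}
Let $J$ be semi-random. Form finitely many vectors from the side information and the trajectory $x(t)$, using linear combinations, time integrals, smooth Lipschitz functions, and multiplication by functions of $J$ that are continuous on a neighborhood of $(-\infty,\lambda_+]$. Their joint empirical law converges in $W_2$, in probability, to the law of the elements of $L^2$ formed in the same way from \eqref{eq:limitsde} and $\sJ$.
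\end{lemma}

\begin{proof}
Choose an orthonormal basis $(n_k)$ of $\cN$ stage by stage. Each $n_k$ can be taken to be a smooth Lipschitz function of finitely many side variables and finitely many previously defined variables $p_j\otimes n_{k'}\in\cG$. Here the $p_j$ are the centered orthonormal polynomials of $\mu$. Such a choice is possible because these cylinder functions are dense. Moreover, they remain cylinder functions under conditional expectation on the previous stage, under removal of the linear part, and under the Gram--Schmidt procedure.

At finite $N$, represent $p_j\otimes n_k$ by the vector $p_j(J)n_k^N$, and evaluate cylinder functions coordinatewise. Since $n_k\perp\cG$, Fact~\ref{fact:se} applies and shows that the empirical laws converge. By construction, $J$ acts asymptotically as $\sJ$ on the linear span of the $n_k$ and the $p_j\otimes n_k$, which is dense in $L^2$.

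All operations in the statement are Lipschitz for $\|\cdot\|_N$, uniformly in $N$, and they are Lipschitz on $L^2$. Continuous functions of $J$ are uniform limits of polynomials. The Euler scheme approximates \eqref{eq:sde} uniformly in $N$, and it also approximates \eqref{eq:limitsde}. The claim follows by approximation.
\end{proof}

\subsection{Proofs of the Theorems}
\begin{proof}[Proof of Theorem \ref{thm:tap}]
By Lemma~\ref{lem:model}, $\Res_\chi(\bar x_{T,\tau},x(T))$ converges in probability to a constant $\Res^\infty(T,\tau,\chi)$. This constant depends on $J$ only through $\mu$. By equicontinuity, the convergence is uniform on compact sets of $(\tau,\chi)$.

To estimate the constant, take $J$ rotationally invariant. Fix $\epsilon$, and let $n$ be given by Proposition~\ref{prop:local}. Let $T$ be large. By Lemma~\ref{lem:entropy}, for infinitely many $N$ the event $\{J\in\cJ_N,\ \sI(T)\le1/n\}$ has probability at least $1/2$. For these $N$, Proposition~\ref{prop:local} and Markov's inequality show that the minimum of the residual over $\tau\in[1/\epsilon,n]$ and $\chi$ is at most $2\epsilon$ with probability at least $1/4$. Its limit is deterministic, so
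\[
\min_{1/\epsilon\le\tau\le n}\ \min_\chi\ \Res^\infty(T,\tau,\chi)\le2\epsilon\qquad\text{for all large }T .
\]
The theorem follows on letting $\epsilon$ tend to zero slowly enough with $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:haar}]
Let $J\in\cJ_N$. By Lemma~\ref{lem:entropy} there is $C_1$ such that $\|x(t_0)\|_N^2\le C_1$ with probability at least $1-\epsilon/3$. Condition on such a value $x_*$, and restart the dynamics from it. Let $n$ be given by Proposition~\ref{prop:local} for $C_1$ and accuracy $\epsilon^2/3$.

The set of times $t\ge1$ with $\sI(t)>1/n$ has measure at most $Cn$. Choose $L\ge n$ so that $(1+Cn)/L\le\epsilon/3$. For $N\ge e^{nL}$, Proposition~\ref{prop:local} applies at all other times in $[1,L]$. Markov's inequality completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:marginal}}\label{sec:marginal}
We work in the limiting model, and $\|\cdot\|$ now denotes the norm of $L^2$. By Lemmas~\ref{lem:entropy} and \ref{lem:model}, $\sup_t\|x(t)\|<\infty$.

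\begin{proposition}[Strictly stable states have Gaussian cavity fields]\label{prop:gauss}
For every $c>0$ there is $C$, independent of $T$ and $\tau$, with the following property. Let $m=\bar x_{T,\tau}$ and $a=\sJ m-Vm$. Suppose that $\Res^\infty(T,\tau,\chi)\le\epsilon\le1/C$ and $\Lambda\le1-c$. Then $\lambda\ge\lambda_++1/C$ and
\[
\|\Pi^\perp a\|\le C\epsilon^{1/4}.
\]
\end{proposition}

\subsection{Forgetting the Randomness at a Set of Sites}
Let $K$ be a conditional expectation or a measure-preserving involution on $L^2(\mathcal A)$. It extends to $L^2$ stage by stage. If $K$ is defined on $\cN^k$, we let it act as $1\otimes K$ on $\cG^{k+1}$. On $L^2(\mathcal A,\cG^{k+1})$ we let it act as the tensor product of the original $K$ with the second quantization of $1\otimes K$ (see \cite{Jan}).

This extension respects products, and it commutes with $\sJ$ and $\Pi$. An involution extends to a measure-preserving involution. A conditional expectation extends to the conditional expectation on a $\sigma$-field $\cF$, and $(1-K)\cG$ is independent of $\cF$.

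For a finite union of intervals $I\subset[0,1]$, consider the conditional expectation that keeps the label $\ell$, and keeps the rest of the side information only when $\ell\notin I$. Let $E_I$ be its extension, let $\cF_I$ be the corresponding $\sigma$-field, and put $Q_I=1-E_I$. These operators have three further properties.
\begin{enumerate}
\item[(a)] $E_IE_{I'}=E_{I\cup I'}$. This holds on $L^2(\mathcal A)$, and the extension respects products.
\item[(b)] $\|Q_Im\|\le C_{T,\tau}|I|^{1/2}$. To see this, solve \eqref{eq:limitsde} with $(s,x(0),B)$ replaced by $(1,0,0)$ on the event $\{\ell\in I\}$. The solution is $\cF_I$-measurable. By Gronwall's inequality it stays within $C_{T,\tau}|I|^{1/2}$ of $x(t)$ up to time $T+\tau$.
\item[(c)] $E_{[0,1]}a=0$. Indeed, reversing the signs of $s$, $x(0)$ and $B$ sends $x(t)$ to $-x(t)$, and it leaves $E_{[0,1]}$ unchanged.
\end{enumerate}
By (a) and (b), $\|Q_Im\|$ depends continuously on the endpoints of an interval $I$.

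\subsection{Proof of Proposition \ref{prop:gauss}}
Here $g_s'(a)$ means $g'(sa)$. The hypotheses give $\|m-M_s(a)\|\le\epsilon$ and $|\E g_s'(a)|\le C\epsilon$. By \eqref{eq:Rprime}, for small $\epsilon$,
\begin{equation}\label{eq:strict}
\|\psi\|^2\le2/c,\qquad\|\psi\|^2\|g_s'(a)\|^2\le1-c/2 .
\end{equation}
By Assumption~\ref{ass}, the first bound keeps $\lambda$ away from $\lambda_+$. In particular $\psi(\sJ)$ has bounded operator norm.

\paragraph{Step 1: Linearization.}
Let $I$ be an interval of length $t$, and put $Q=Q_I$. Define
\[
\delta=Qm,\qquad v=Qa=(\sJ-V)\delta,\qquad n=\delta/\chi-v=(\lambda-\sJ)\delta .
\]
Then $v=\psi(\sJ)n$.

Put $\bar a=a-v$. Let $\bar s$ equal $1$ if $\ell\in I$, and $s$ otherwise. Both are $\cF_I$-measurable. We can write
\[
M_s(a)=M_{\bar s}(\bar a)+\chi(1+e)v+\varrho,\qquad e=\int_0^1g'_{\bar s}(\bar a+rv)\,dr,\qquad\varrho=M_s(a)-M_{\bar s}(a).
\]
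The variable $e$ is bounded. Since $M$ is linear up to a bounded term, $\varrho$ is bounded too, and it vanishes unless $\ell\in I$. Applying $Q$ gives
\begin{equation}\label{eq:lin}
n=Q(ev)+Q\varrho/\chi+O(\epsilon).
\end{equation}
We have $\|\varrho\|\le C\sqrt t$. The $L^4$ norm of a centered Gaussian variable is at most twice its $L^2$ norm, so also $\|\Pi\varrho\|\le2\|\varrho\|_{4/3}\le Ct^{3/4}$.

Let $e_0=g'_{\bar s}(\bar a)-\E g'_{\bar s}(\bar a)$. This variable is bounded, centered and $\cF_I$-measurable. Both $e$ and $g_s'(a)$ are within $C(\|\delta\|+\sqrt t+\epsilon)$ of $e_0$ in $L^2$. Hence
\[
\omega:=\|e-e_0\|_4\le C(\|\delta\|+\sqrt t+\epsilon)^{1/2}.
\]
Suppose for now that $\|\delta\|$, $t$ and $\epsilon$ are at most a small constant $\delta_0=\delta_0(c)$. Then \eqref{eq:strict} gives $\gamma:=\|\psi\|\|e_0\|\le1-c/8$.

\paragraph{Step 2: The increment is almost Gaussian.}
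Let $\xi\in Q\cG$. It is independent of $\cF_I$. So $e_0\xi$ is orthogonal to both $E_I\cG$ and $Q\cG$, and its norm is $\|e_0\|\|\xi\|$. Moreover $\|(e-e_0)\xi\|\le2\omega\|\xi\|$.

Since $\Pi n\in Q\cG$, testing \eqref{eq:lin} against such $\xi$ yields
\[
\|\Pi n\|\le\|e_0\|\|\Pi^\perp v\|+2\omega\|v\|+C(t^{3/4}+\epsilon).
\]
On the other hand, \eqref{eq:psi} gives $\|\Pi^\perp v\|\le\|\psi\|\|\Pi n\|$. As $\gamma\le1-c/8$, the two bounds combine to
\begin{equation}\label{eq:nongauss}
\|\Pi^\perp v\|+\|\Pi n\|\le C\big(\omega\|v\|+t^{3/4}+\epsilon\big).
\end{equation}

\paragraph{Step 3: The increment is small.}
By \eqref{eq:psi} and \eqref{eq:lin}, and because $\Pi v\in Q\cG$,
\[
\|v\|\le\|\psi\|\|n\|+C\|\Pi n\|,\qquad
\|n\|\le(\|e_0\|+2\omega)\|v\|+C\big(\|\Pi^\perp v\|+\sqrt t+\epsilon\big).
\]
Together with \eqref{eq:nongauss}, this gives $\|v\|\le(\gamma+C\omega)\|v\|+C(\sqrt t+\epsilon)$. If $\delta_0$ is small enough, the first term on the right can be absorbed. Since $\delta=\chi(n+v)$, we obtain
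\begin{equation}\label{eq:boot}
\|\delta\|\le\delta_0\quad\Longrightarrow\quad\|v\|+\|\delta\|\le C(\sqrt t+\epsilon).
\end{equation}

Take $t$ and $\epsilon$ so small that $C(\sqrt t+\epsilon)<\delta_0$. Let the interval grow continuously from a point to $I$. Then $\|\delta\|$ varies continuously from zero, and by \eqref{eq:boot} it cannot reach $\delta_0$. So the conclusion of \eqref{eq:boot} holds for $I$. This argument uses only the continuity provided by (b), and not the constant $C_{T,\tau}$.

\paragraph{Step 4: Summation.}
Partition $[0,1]$ into intervals $I_j$ of equal length $t\in[\epsilon,2\epsilon]$. For each of them, $\|v\|\le C\sqrt t$ and $\omega\le Ct^{1/4}$. So \eqref{eq:nongauss} gives $\|Q_{I_j}\Pi^\perp a\|\le Ct^{3/4}$.

By (a), the projections $E_{I_j}$ commute and their product is $E_{[0,1]}$. Hence $1-E_{[0,1]}\le\sum_jQ_{I_j}$, which is the Efron--Stein inequality in this setting. Using (c),
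\[
\|\Pi^\perp a\|^2\le\sum_j\|Q_{I_j}\Pi^\perp a\|^2\le Ct^{-1}t^{3/2}\le C\sqrt\epsilon .
\]
This proves the proposition. \qed

\subsection{Identification of the Limit}
\begin{proof}[Proof of Theorem \ref{thm:marginal}]
Pass to a subsequence along which $\chi(T_k)\to\chi$ and $\|a(T_k)\|\to\sigma$. By Theorem~\ref{thm:tap} and Proposition~\ref{prop:gauss}, we have $G^{-1}(\chi)>\lambda_+$. Moreover, there are $a_k\in\cG$ of variance $\sigma^2$ with $\|a_k-a(T_k)\|\to0$. Each $a_k$ is independent of $s$.

Define $M$, $g$ and $\psi$ using the limit $\chi$. Since the residual tends to zero,
\[
\E g'(\sigma Z)=0,\qquad\|a_k-\psi(\sJ)g_s(a_k)\|\to0 .
\]
By Gaussian integration by parts, the first identity gives $g_s(a_k)\in\cN$. The second identity and \eqref{eq:psi} then give $\sigma^2=\|\psi\|^2\E g(\sigma Z)^2$. By \eqref{eq:strict}, $\gamma^2:=\|\psi\|^2\E g'(\sigma Z)^2<1$. These are the conditions \eqref{eq:rs}. So $(\chi,q)$, with $q=\E M(\sigma Z)^2$, is a stable RS solution.

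In the limiting model, \eqref{eq:amp} reads $z^{(t+1)}=\psi(\sJ)g_s(z^{(t)})$. By induction, for every $t\ge1$ the iterate $z^{(t)}$ lies in $\cG$ and has variance $\sigma^2$, and $g_s(z^{(t)})\in\cN$.

If $X$ and $X'$ are centered jointly Gaussian variables of variance $\sigma^2$, then
\[
\E(g(X)-g(X'))^2\le\E g'(\sigma Z)^2\,\E(X-X')^2 .
\]
This follows from the Hermite expansion of $g$ and the inequality $1-\rho^j\le j(1-\rho)$ for $\rho\in[-1,1]$. Applying it conditionally on $s$, and using \eqref{eq:psi}, we obtain
\[
\|z^{(t+1)}-a_k\|\le\gamma\,\|z^{(t)}-a_k\|+o_k(1).
\]
Thus $\limsup_k\|z^{(t)}-a(T_k)\|\le2\sigma\gamma^{t-1}$. Lemma~\ref{lem:model} transfers this bound to finite $N$.

Finally, $\limsup_T\Lambda(T)\le1$ by Theorem~\ref{thm:tap}. If there is no stable RS solution, the argument above excludes $\liminf_T\Lambda(T)<1$. Hence $\Lambda(T)\to1$.
\end{proof}

\end{document}
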